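\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Sz}{\mathbf{Sz}}
\newcommand{\bS}{\mathbf S}
\newcommand{\ovl}{\overline}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\sing}{\mathrm{sing}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Complete scattering data]{Complete scattering data for CMV matrices of
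Szeg\H{o} class: Ablowitz--Ladik and nonlinear Schr\"odinger equations in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The reflection coefficient does not determine a CMV matrix with square summable
coefficients, nor a Dirac operator with an $L^2$ potential. We identify the missing
scattering datum. It is the defect in the Gelfand--Levitan--Marchenko equation outside
$H^2$, a closed shift-invariant quadratic form. We prove that every such form occurs, and
that with it the scattering transform becomes a bijection on the whole Szeg\H{o} class.
The form encodes the embedded singular spectrum and is an integral of motion. This solves
the defocusing Ablowitz--Ladik and cubic Schr\"odinger equations by inverse scattering for
all square summable initial data.
\end{abstract}

\maketitle

\section{Introduction}

Let $a=\{a_n\}_{n\in\bbZ}$ be a sequence in the unit disk $\bbD$, and let
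\[
\Theta_n=\begin{bmatrix}\ovl a_n&\rho_n\\ \rho_n&-a_n\end{bmatrix},
\qquad \rho_n=\sqrt{1-|a_n|^2},
\]
act on the coordinates $n,n+1$ of $\ell^2(\bbZ)$. The two-sided CMV matrix is the unitary
operator $\fA=(\bigoplus\Theta_{2n-1})(\bigoplus\Theta_{2n})$. We write $a\in\Sz$ (the
\emph{Szeg\H{o} class}) if $\sum|a_n|^2<\infty$. Nothing else is assumed about $a$.

Below $z\in\bbD$, $t\in\bbT$, and $m$ is the normalized Lebesgue measure. The projections
of $L^2$ onto $H^2$ and $H^2_-$ are $P_\pm$. The Smirnov class is $N^+$, and
$N^-=\{\ovl{tF}:F\in N^+\}$. Functions in $N^-$ are analytic for $|z|>1$ and vanish at
infinity. Recall that $N^+\cap L^2=H^2$ and $N^-\cap L^2=H^2_-$.

\subsection{Spectral characteristics}
Let $\phi_n/z$ and $\cE_n$ be the Schur functions with the Schur parameters
$a_n,a_{n+1},\dots$ and $\ovl a_{n-1},\ovl a_{n-2},\dots$, respectively:
\begin{equation}\label{schur}
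\phi_n=z\,\frac{a_n+\phi_{n+1}}{1+\ovl a_n\phi_{n+1}},\qquad
\cE_{n+1}=\frac{\ovl a_n+z\cE_n}{1+a_nz\cE_n}.
\end{equation}
By the Szeg\H{o} theorem \cite{Si}, there are outer functions $\psi_n,\eta_n$ with
\[
|\psi_n|^2=1-|\phi_n|^2,\quad |\eta_n|^2=1-|\cE_n|^2,\qquad
\psi_n(0)=\prod_{k\ge n}\rho_k,\quad \eta_n(0)=\prod_{k<n}\rho_k .
\]
We put $A_n=1/\psi_n$ and $B_n=\phi_n/\psi_n$. The spectral measure $\sigma_n$ of $\fA$
for the $n$-th basis vector is given by
\begin{equation}\label{sigma}
\frac{1-\cE_n\phi_n}{1+\cE_n\phi_n}(z)=\int_\bbT\frac{t+z}{t-z}\,\sigma_n(dt),
\qquad \sigma_n=w_n\,m+\sigma_n^{\sing}.
\end{equation}
This is Khrushchev's formula \cite[Section 9.2]{Si}, with the endpoint of the half-line
sent to $-\infty$.

\subsection{Direct scattering}
The \emph{reflection} and \emph{transmission coefficients} are defined by
\begin{equation}\label{sT}
t^ns=-\frac{\cE_n\ovl A_n+\ovl B_n}{A_n+\cE_nB_n},\qquad
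T=\frac{\psi_n\eta_n}{1+\cE_n\phi_n}.
\end{equation}
They do not depend on $n$ (Lemma \ref{ident}). The function $s$ lies in
\[
\bS=\{s\in L^\infty:\ |s|\le1,\ \log(1-|s|^2)\in L^1\}.
\]
For any $s\in\bS$, the letter $T$ denotes the outer function with $|T|^2=1-|s|^2$ and
$T(0)>0$. This agrees with \eqref{sT}.

\begin{definition}
For $s\in\bS$, the space $X_s$ consists of all $F\in N^+$ such that
\[
u:=TF\in H^2\quad\text{and}\quad v:=sF+G\in H^2\ \text{ for some }G\in N^-.
\]
Such a $G$ is unique. We put $\|F\|_s^2=\|u\|^2+\|v\|^2$, and denote by $\ell_s(F)$ the
coefficient of $1/z$ in $G$.
\end{definition}

Every function $F$ analytic in $\bbD$ has a unique formal expansion
$F=\sum_{n\ge0}c_nz^nA_n$. The lower triangular map $\cL F=\{c_n\}_{n\ge 0}$ is the
\emph{transformation operator} of Golinskii, Kheifets, Peherstorfer and Yuditskii. They
proved the Gelfand--Levitan--Marchenko equation
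\cite[Proposition 5.7, Theorem 5.10]{GKPY}, which reads
\begin{equation}\label{glm}
\|\cL F\|_{\ell^2}^2=\|F\|^2-\|P_-sF\|^2=\|F\|_s^2,\qquad F\in H^2 .
\end{equation}
On the larger space $X_s$ this equality can fail. We study its defect
\[
Q_a(F)=\|\cL F\|^2_{\ell^2}-\|F\|_s^2,\qquad F\in X_s,
\]
where the value $+\infty$ is allowed.

\begin{definition}
A \emph{norming form} for $s\in\bS$ is a function $Q:X_s\to[0,\infty]$ such that
\begin{enumerate}
\item $\dom Q=\{Q<\infty\}$ is a linear manifold, $Q$ is a Hermitian form on it, and $Q$
is lower semicontinuous on $X_s$;
\item $Q=0$ on $H^2$;
\item $Q(zF)=Q(F)$ for all $F\in X_s$.
\end{enumerate}
We set $Q=\infty$ outside $X_s$.
\end{definition}

Condition (1) says that $Q$ is a closed form, not necessarily densely defined: $\dom Q$
is complete in the norm $(\|F\|_s^2+Q(F))^{1/2}$. By (2), $Q(F+h)=Q(F)$ for $h\in H^2$.

\subsection{Main objectives and results}
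A Faddeev--Marchenko theory should supply data that determine the operator, a description
of all admissible data, a reconstruction procedure, and a simple law of evolution. In the
Szeg\H{o} class the reflection coefficient fails the first requirement. Volberg and
Yuditskii \cite{VY} discovered this for Jacobi matrices; see \cite{TT} for the present
setting and \cite{BD} for Dirac operators. Bessonov and Gubkin \cite[Section 1.3]{BG1}
point to this loss of information as the obstacle to solving the Ablowitz--Ladik equation
in $\ell^2$ directly by inverse scattering. We show that the pair $(s,Q_a)$ meets all
four requirements.

\begin{theorem}\label{main}
The map $a\mapsto(s,Q_a)$ is a bijection of $\Sz$ onto the set of all pairs $(s,Q)$,
where $s\in\bS$ and $Q$ is a norming form for $s$. Its inverse is given by
\begin{equation}\label{recon}
\ovl a_n=\ell_{t^ns}(F_n),\qquad n\in\bbZ,
\end{equation}
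where $F_n$ is the unique minimizer of $\|F\|^2_{t^ns}+Q(F)$ subject to $F(0)=1$.
\end{theorem}

The bijection is continuous in both directions (Proposition \ref{homeo}). The next
theorem shows that $Q_a$ generalizes the classical sum over bound states.

\begin{theorem}\label{struct}
Let $\cD(\phi_0)$ be the de Branges--Rovnyak space with the reproducing kernel
$(1-\phi_0(z)\ovl{\phi_0(\zeta)})/(1-z\ovl\zeta)$. Then $\dom Q_a=A_0\,\cD(\phi_0)$, and
on this domain
\begin{equation}\label{Qsing}
Q_a(F)=\int_\bbT|\psi_0F|^2\,d\sigma_0^{\sing},
\end{equation}
with nontangential values of $\psi_0F$. The matrix $\fA$ is absolutely continuous if and
only if $Q_a$ takes only the values $0$ and $\infty$.
\end{theorem}

Both the measure and the domain carry information. One function $s$ can be compatible with
every singular spectral type on a Cantor set (Proposition \ref{anytype}). Also, whenever
$s$ has two preimages, it has two absolutely continuous ones (Corollary \ref{extreme}).

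\begin{theorem}\label{AL}
Let $a(\tau)$ solve the Ablowitz--Ladik equation
$\dot a_n=i\rho_n^2(a_{n-1}+a_{n+1})$, and let $a(0)\in\Sz$ have the data $(s,Q)$. Then
$a(\tau)$ has the data $(e^{-i\tau(t+\ovl t)}s,\ Q)$.
\end{theorem}

In Section \ref{secNLS} we transfer the data to the line by $z=(k-i)/(k+i)$.

\begin{theorem}\label{NLS}
The map $q\mapsto(s,Q_q)$ is a bijection of $L^2(\bbR)$ onto the set of all pairs
$(s,Q)$, where $|s|\le1$, $\log(1-|s|^2)\in L^1(\bbR)$, and $Q$ is a norming form for
$s$. Let $q(\tau)$ be the solution of
\begin{equation}\label{nls}
iq_\tau+q_{xx}=2|q|^2q
\end{equation}
whose initial value in $L^2(\bbR)$ has the data $(s,Q)$. Then $q(\tau)$ has the data
\[
s_\tau=e^{i\tau k^2}s,\qquad Q_{q(\tau)}=\ovl Q\,|\,X_{s_\tau},
\]
where $\ovl Q$ is the time-independent extension \eqref{Qbar} of $Q|X_s$.
\end{theorem}

We comment on earlier work. For the half-line, uniqueness is equivalent to Arov regularity
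\cite[Theorem 3.1]{GKPY}. The solutions with the smallest and the largest norming form
correspond to the two Hardy spaces of Volberg and Yuditskii \cite{VY}, and Section
\ref{secinv} follows their reproducing kernel method. See \cite{KPY,PVY} for CMV matrices;
the latter paper includes eigenvalues outside the essential spectrum. Tao and Thiele
\cite{TT} reduced the description of all preimages of $s$ to the factorizations of a
certain middle factor (compare Arov's regular--singular factorization \cite{Ar}), and
parametrized them for rational data. Rybkin \cite{Ry} used norming constants of finitely
many embedded eigenvalues for the KdV equation. Approaches to integrable flows through
Weyl functions appear in \cite{KWXZ} and \cite{KdV}.

To our knowledge, the norming forms, the bijection and the conservation law are new. The
main tool is Proposition \ref{defect}: $Q_a$ measures the loss of compactness when $a$ is
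approximated by rapidly decaying data. This idea is modelled on the extra term in relaxed
Dirichlet problems \cite{DM}. We do not obtain an effective test for a given $s$ to have
only one norming form.

\section{Schur algorithm}

By \cite[Lemma 4.1]{GKPY},
\begin{equation}\label{AB}
\rho_nA_n=A_{n+1}+\ovl a_nB_{n+1},\qquad \rho_nB_n=z(B_{n+1}+a_nA_{n+1}).
\end{equation}
On $\bbT$ we have $|A_n|^2-|B_n|^2=1$. Since $\|\psi_n-1\|^2+\|\phi_n\|^2=2-2\psi_n(0)$,
\begin{equation}\label{ABlim}
A_n\to1,\quad B_n\to0\qquad(n\to+\infty)
\end{equation}
in measure on $\bbT$ and locally uniformly in $\bbD$.

\begin{lemma}\label{ident}
The functions $s$ and $T$ in \eqref{sT} do not depend on $n$. The function $T$ is outer,
$|T|^2=1-|s|^2$, and $T(0)=\prod_{n\in\bbZ}\rho_n$. The functions
\begin{equation}\label{uv}
TA_n=\frac{\eta_n}{1+\cE_n\phi_n},\qquad
t^nsA_n+\ovl B_n=-\frac{\cE_n\psi_n}{1+\cE_n\phi_n}
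\end{equation}
belong to $H^2$, and the sum of their squared moduli is $w_n$.
\end{lemma}

\begin{proof}
By \eqref{schur} and \eqref{AB},
\begin{align*}
\rho_n(A_n+\cE_nB_n)&=(1+a_nt\cE_n)(A_{n+1}+\cE_{n+1}B_{n+1}),\\
\rho_n(\cE_n\ovl A_n+\ovl B_n)&=\ovl t\,(1+a_nt\cE_n)(\cE_{n+1}\ovl A_{n+1}+\ovl B_{n+1}).
\end{align*}
Hence $s$ is independent of $n$. Further,
\[
1-|s|^2=\frac{(1-|\cE_n|^2)(1-|\phi_n|^2)}{|1+\cE_n\phi_n|^2},
\]
and $1+\cE_n\phi_n$ is outer. This gives the claims about $T$. Formulas \eqref{uv} follow
from $|A_n|^2-|B_n|^2=1$. Their right-hand sides lie in $N^+$, and their squared moduli
add up to $(1-|\cE_n\phi_n|^2)/|1+\cE_n\phi_n|^2=w_n\in L^1$.
\end{proof}

In particular, $s+\ovl B_0/A_0\in H^\infty$. So the Hankel operator $P_-s|H^2$ in
\eqref{glm} is the one used in \cite{GKPY}.

A superscript $N$ will label the terms of a sequence and the objects attached to them.

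\begin{lemma}\label{cont}
Let $a^N,a\in\Sz$. Then $a^N\to a$ in $\ell^2$ if and only if $a^N_n\to a_n$ for each $n$
and $T^N(0)\to T(0)$. In this case $s^N\to s$ and $T^N\to T$ in measure, and
$A_n^N\to A_n$ locally uniformly for each $n$.
\end{lemma}

\begin{proof}
We have $-2\log T(0)=\sum\log\rho_n^{-2}$. Also $|a_n|^2\le\log\rho_n^{-2}\le C|a_n|^2$,
where $C$ depends only on $\sup|a_n|<1$. So the equivalence follows from the generalized
dominated convergence theorem.

Suppose $a^N\to a$. Then $\phi_n^N\to\phi_n$ weakly in $H^2$ and
$\psi^N_n(0)\to\psi_n(0)$. Any weak limit point $g$ of $\psi_n^N$ satisfies
$|g|^2+|\phi_n|^2\le1$. Thus $g/\psi_n$ is a Schur function equal to $1$ at the origin,
and $g=\psi_n$. The unit vectors $(\phi_n^N,\psi_n^N)$ therefore converge weakly to the
unit vector $(\phi_n,\psi_n)$, hence in norm. The same holds for $(\cE_n^N,\eta_n^N)$. It
remains to use \eqref{sT}.
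\end{proof}

\section{Model space and transformation operator}

For $F\in X_s$ write $J_sF=(u,v)\in H^2\oplus H^2$. Then
\begin{equation}\label{TG}
\ovl TG=\ovl Tv-s\,\frac{\ovl T}{T}\,u\in H^2_-,\qquad \|\ovl TG\|\le\|F\|_s .
\end{equation}
Conversely, if $u,v\in H^2$ and $\ovl Tv-s(\ovl T/T)u\in H^2_-$, then $u/T\in X_s$ and
$J_s(u/T)=(u,v)$. So the range of $J_s$ is closed, and $X_s$ is a Hilbert space. Point
evaluations and $\ell_s$ are continuous on it. For $F\in H^2$ we have $v=P_+sF$ and
$G=-P_-sF$.

Let $F$ be analytic in $\bbD$. Multiplying the defining relation by $t$ or $\ovl t$, we
see that $F\in X_s$ if and only if $zF\in X_s$, and
\begin{equation}\label{shift}
J_s(zF)=(zu,\ zv-\ell_s(F)),\qquad
\|F\|_{ts}^2=\|zF\|_s^2=\|F\|_s^2+|\ell_s(F)|^2 .
\end{equation}
Hence the spaces $X_{t^ns}$, $n\in\bbZ$, coincide and have equivalent norms. They have the
same norming forms.

In this section and the next, $F^N\to F$ means convergence of each Taylor coefficient.

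\begin{lemma}\label{weak}
Let $s^N,s\in\bS$, and let $s^N\to s$, $T^N\to T$ in measure. Let $F^N\in X_{s^N}$,
$\sup\|F^N\|_{s^N}<\infty$ and $F^N\to F$. Then $F\in X_s$ and $J_{s^N}F^N\to J_sF$
weakly. Moreover, $F^N\to F$ and $G^N\to G$ locally uniformly in $|z|<1$ and $|z|>1$,
respectively.
\end{lemma}

\begin{proof}
Let $(u,v)$ be a weak limit point of $(u^N,v^N)$. Comparing Taylor coefficients gives
$u=TF$. The multipliers in \eqref{TG} are bounded by $1$ and converge in measure, so the
inclusion \eqref{TG} passes to the weak limit. Thus $F\in X_s$ and $(u,v)=J_sF$, and also
$\ovl{T^N}G^N\to\ovl TG$ weakly. Finally, $T^N\to T$ locally uniformly, and $T$ has no
zeros in $\bbD$.
\end{proof}

Call $a\in\Sz$ \emph{tame} if $\|s\|_\infty<1$. Finitely supported sequences are tame,
since for them $1/T$ is a polynomial. Fix tame sequences $a^N\to a$ in $\ell^2$. Call a
sequence $F^N\in H^2$ \emph{admissible} for $F$ if $F^N\to F$ and
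$\sup\|F^N\|_{s^N}<\infty$.

\begin{proposition}\label{defect}
A function $F$ has an admissible sequence if and only if $\cL F\in\ell^2$. In this case
$F\in X_s$, and every admissible sequence satisfies
\begin{equation}\label{def}
Q_a(F)\le\liminf_{N\to\infty}\|J_{s^N}F^N-J_sF\|^2 .
\end{equation}
For some admissible sequence, called \emph{optimal}, the squared norms on the right
converge to $Q_a(F)$.
\end{proposition}

\begin{proof}
Let $F^N$ be admissible. By Lemma \ref{weak} and \eqref{glm}, $F\in X_s$ and
\[
\|J_{s^N}F^N-J_sF\|^2=\|\cL^NF^N\|^2-\|F\|_s^2+o(1).
\]
By Lemma \ref{cont}, the triangular matrices $\cL^N$ converge to $\cL$ entrywise. Fatou's
lemma gives $\|\cL F\|\le\liminf\|\cL^NF^N\|<\infty$, and \eqref{def} follows.

Conversely, let $\cL F=\{c_n\}\in\ell^2$ and put
\begin{equation}\label{recov}
F^N=\sum_{n=0}^Nc_nz^nA_n^N .
\end{equation}
By \eqref{uv} and tameness, $F^N\in H^2$. Clearly $F^N\to F$, and by \eqref{glm}
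\[
\|F^N\|^2_{s^N}=\sum_{n\le N}|c_n|^2\to\|\cL F\|^2 .
\]
So this sequence is optimal.
\end{proof}

\begin{corollary}\label{isnorming}
$Q_a$ is a norming form for $s$.
\end{corollary}

\begin{proof}
By Proposition \ref{defect}, $Q_a\ge0$. On its domain it is a difference of Hermitian
forms. It is lower semicontinuous by Fatou's lemma, and it vanishes on $H^2$ by
\eqref{glm}.

Let $F^N$ be optimal for $F$. Then $zF^N$ is admissible for $zF$, and
$\ell_{s^N}(F^N)\to\ell_s(F)$ by Lemma \ref{weak}. So \eqref{shift} and \eqref{def} give
$Q_a(zF)\le Q_a(F)$.

Now let $F^N$ be optimal for $zF$. Then $F^N(0)\to0$, so $F^N-F^N(0)$ is optimal as well.
By \eqref{shift}, division by $z$ increases neither the norms nor the distances in
\eqref{def}. Hence $Q_a(F)\le Q_a(zF)$.
\end{proof}

\section{Inverse scattering}\label{secinv}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Injectivity.} The pair $(s,Q_a)$ determines $\|\cL F\|$ for all $F$. Subject to
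$F(0)=1$, the minimum of $\|\cL F\|$ equals $1/A_0(0)$ and is attained only at
$A_0/A_0(0)$. This determines $A_0$. By \eqref{uv}, $\ovl B_0$ is the function $G$ attached
to $A_0\in X_s$. So $\phi_0$ is determined, and then \eqref{sT} gives $\cE_0$. Their Schur
parameters give $a$.

\emph{Surjectivity.} Let $s\in\bS$, and let $Q$ be a norming form for $s$. We proceed in
four steps.

\emph{Step 1. The recurrence.} For $n\in\bbZ$ let $M_n$ be the space of pairs $(F,G)$ with
$F\in\dom Q$, $G\in N^-$ and $t^nsF+G\in L^2$. Its norm is
\begin{equation}\label{Mnorm}
\begin{split}
\|(F,G)\|_n^2&=\|TF\|^2+\|t^nsF+G\|^2+Q(F)\\
&=\|\ovl TG\|^2+\|F+\ovl{t^ns}\,G\|^2+Q(F).
\end{split}
\end{equation}
The two expressions agree because the integrands agree pointwise.

Let $Y_n$ be $\dom Q$ with the squared norm $\|F\|^2_{t^ns}+Q(F)$. For a given $F$, the
possible $G$ differ by elements of $H^2_-$, and exactly one of them makes $t^nsF+G$
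analytic. Thus $M_n\cong Y_n\oplus H^2_-$ is a Hilbert space.

Let $\lambda(G)$ be the coefficient of $1/z$ in $G$. By \eqref{Mnorm}, the functionals
$F(0)$ and $\lambda(G)$ have norms $\kappa_n,\tilde\kappa_n\le1/T(0)$ on $M_n$. Since
$(1,0)$ and $(0,\ovl t)$ are unit vectors, $\kappa_n,\tilde\kappa_n\ge1$. Let
$\fe_n,\ff_n$ be the unit vectors with
\[
\langle(F,G),\fe_n\rangle=F(0)/\kappa_n,\qquad
\langle(F,G),\ff_n\rangle=\lambda(G)/\tilde\kappa_n .
\]
The maps $U(F,G)=(zF,G)$ and $V(F,G)=(F,\ovl tG)$ are isometries of $M_{n+1}$ onto
$M_n\ominus\fe_n$ and $M_n\ominus\ff_n$, respectively. For $U$ this uses $Q(zF)=Q(F)$,
including infinite values.

Since $UV=VU$, the space $M_n\ominus UVM_{n+2}$ has the two orthonormal bases
$\{\fe_n,U\ff_{n+1}\}$ and $\{V\fe_{n+1},\ff_n\}$. The transition matrix has the positive
diagonal entries $\kappa_{n+1}/\kappa_n$ and $\tilde\kappa_{n+1}/\tilde\kappa_n$. Being
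unitary, it has the form
\[
V\fe_{n+1}=\rho_n\fe_n-\ovl a_nU\ff_{n+1},\qquad \ff_n=a_n\fe_n+\rho_nU\ff_{n+1},
\]
with $a_n\in\bbD$ and $\rho_n=\sqrt{1-|a_n|^2}=\kappa_{n+1}/\kappa_n$. Hence
$\prod\rho_n\ge T(0)>0$, that is, $a\in\Sz$.

Let $W_n$ be the matrix function on $\bbT$ with the rows $\fe_n$ and $t\ff_n$. The last
relations become
\begin{equation}\label{Wrec}
W_n=\frac1{\rho_n}\begin{bmatrix}1&\ovl a_n\\ a_nt&t\end{bmatrix}W_{n+1}
\begin{bmatrix}1&0\\0&\ovl t\end{bmatrix}.
\end{equation}

\emph{Step 2. $W_n\to I$ in measure as $n\to+\infty$.} Write $\fe_n=(F_{(n)},G_{(n)})$ and
$y_n=F_{(n)}+\ovl{t^ns}\,G_{(n)}$. By \eqref{Mnorm}, $\|y_n\|\le1$, and $\ovl TG_{(n)}$
lies in the unit ball of $H^2_-$. Therefore $\ovl t^{\,n}\ovl TG_{(n)}\to0$ weakly. Take a
subsequence with $y_n\to y$ weakly. Along it,
\[
TF_{(n)}=Ty_n-\ovl s\,(T/\ovl T)\,\ovl t^{\,n}\ovl TG_{(n)}\to Ty
\]
weakly. So $Ty\in H^2$, whence $y\in H^2$ and $\kappa_n=F_{(n)}(0)\to y(0)$. As
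$|y(0)|\le1$, we get $\kappa_n\to1$.

For $\ff_n=(F_{(n)},G_{(n)})$ put $y_n=t^nsF_{(n)}+G_{(n)}$. Now $t^nTF_{(n)}\to0$ weakly.
So along a subsequence $\ovl TG_{(n)}\to\ovl Ty$ weakly, with $\|y\|\le1$. Then
$y\in H^2_-$ and $\tilde\kappa_n\to\lambda(y)$. Thus $\tilde\kappa_n\to1$.

It follows that
\[
\|\fe_n-(1,0)\|_n^2=2-2/\kappa_n\to0,\qquad
\|\ff_n-(0,\ovl t)\|_n^2=2-2/\tilde\kappa_n\to0 .
\]
The norm \eqref{Mnorm} dominates $\|TF\|$ and $\|\ovl TG\|$, and the claim follows.

\emph{Step 3. Identification of $s$.} Let $A_n,B_n$ belong to the sequence $a$ just
constructed. By \eqref{AB}, the matrices
\[
W_n^0=\begin{bmatrix}A_n&\ovl B_n\\ B_n&\ovl A_n\end{bmatrix}
\]
also satisfy \eqref{Wrec}. Hence the matrix norm $\|(W_n^0)^{-1}W_n-I\|$, as a function on
$\bbT$, does not depend on $n$. By Step 2 and \eqref{ABlim}, it tends to zero in measure.
Therefore
\begin{equation}\label{en}
\fe_n=(A_n,\ovl B_n),\qquad n\in\bbZ .
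\end{equation}
Since $\fe_n\perp\{0\}\oplus H^2_-$, we have $t^nsA_n+\ovl B_n\in H^2$. By \eqref{uv}, the
same holds for the reflection coefficient $s'$ of $a$. Subtracting and multiplying by
$\psi_n$, we get $t^n(s-s')\in H^2$ for every $n\in\bbZ$. So $s=s'$.

\emph{Step 4. Identification of $Q$.} By \eqref{en}, $A_n$ is a unit vector of $Y_n$
orthogonal to the functions that vanish at $0$. For $n\ge0$, multiplication by $z^n$ maps
$Y_n$ isometrically onto the subspace of $Y_0$ of functions vanishing to order at least
$n$. These subspaces have zero intersection. So $\{z^nA_n\}_{n\ge0}$ is an orthonormal
basis of $Y_0$. This means that $\dom Q=\{F:\cL F\in\ell^2\}$ and
$\|F\|_s^2+Q(F)=\|\cL F\|^2$. Hence $Q=Q_a$.

Finally, the minimizer in \eqref{recon} is $F_n=A_n/A_n(0)$. Its function $G$ is
$\ovl B_n/A_n(0)$, and $B_n=a_nA_n(0)z+O(z^2)$. This proves \eqref{recon}.
\end{proof}

By \eqref{recon}, the shifted sequence $\{a_{k+n}\}_k$ has the data $(t^ns,Q_a)$.

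Put $I_a(F)=\|F\|_s^2+Q_a(F)=\|\cL F\|^2$. One says that $I_{a^N}$
\emph{$\Gamma$-converges} to $I_a$ if $I_a(F)\le\liminf I_{a^N}(F^N)$ whenever $F^N\to F$,
and every $F$ admits $F^N\to F$ with $I_{a^N}(F^N)\to I_a(F)$.

\begin{proposition}\label{homeo}
We have $a^N\to a$ in $\ell^2$ if and only if $s^N\to s$ in measure, $T^N(0)\to T(0)$, and
$I_{a^N}$ $\Gamma$-converges to $I_a$.
\end{proposition}

\begin{proof}
Necessity follows from Lemma \ref{cont}, Fatou's lemma and \eqref{recov}.

Conversely, the argument of Lemma \ref{cont}, applied to the pairs $(s^N,T^N)$, gives
$T^N\to T$ in $L^2$. The minimizers $F_0^N$ satisfy $I_{a^N}(F_0^N)\le1$, so they form a
normal family. By $\Gamma$-convergence, every limit point is the minimizer $F_0$, and the
minima converge to $\mu=\psi_0(0)^2$. By Lemma \ref{weak}, the attached functions $v$ and
$G$ converge too. By \eqref{uv},
\[
\phi_0=\ovl G/F_0,\qquad \cE_0=-F_0v/(\mu+\ovl Gv).
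\]
So $a_n^N\to a_n$ for each $n$, and Lemma \ref{cont} applies.
\end{proof}

\section{Singular spectrum and regularity}

\begin{proof}[Proof of Theorem \ref{struct}]
Put $C_n=A_n(z)\ovl{A_n(\zeta)}-B_n(z)\ovl{B_n(\zeta)}$. By \eqref{AB},
\[
C_n=(1-z\ovl\zeta)A_n(z)\ovl{A_n(\zeta)}+z\ovl\zeta\,C_{n+1}.
\]
Summing and using \eqref{ABlim}, we see that $Y_0$ has the reproducing kernel
$C_0/(1-z\ovl\zeta)$. Thus $Y_0=A_0\cD(\phi_0)$ isometrically.

Let $J_sA_0=(u,v)$, as given by \eqref{uv}, and let $B_0=\sum_{j\ge1}b_jz^j$. For $n\ge1$
we have $J_s(z^nA_0)=(z^nu,\,z^nv-p_n)$, where $p_n=\sum_{j=1}^n\ovl b_jz^{n-j}$. The
number $\langle p_n,v\rangle$ is conjugate to the $n$-th Taylor coefficient of
\[
B_0v=-\frac{\cE_0\phi_0}{1+\cE_0\phi_0}=\sum_{j\ge1}z^j\int\ovl t^{\,j}\,d\sigma_0 .
\]
Also $\cL(z^nA_0)\perp\cL A_0$. So the sesquilinear form of $Q_a$ satisfies
\[
Q_a(z^nA_0,A_0)=\int t^n\,d\sigma_0-\int t^nw_0\,dm=\int t^n\,d\sigma_0^{\sing}.
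\]
This holds for $n=0$ too, since $\|\cL A_0\|=1$. By shift invariance, \eqref{Qsing} is true
for $F=pA_0$ with $p$ a polynomial.

We now use three known facts. First, polynomials are dense in $\cD(\phi_0)$, because
$\log(1-|\phi_0|^2)\in L^1$. Second, $\cD(\phi_0)$ lies contractively in
$\cD(-\cE_0\phi_0)$, and the latter space is the isometric image of the closure of the
polynomials in $L^2(\sigma_0)$ under the normalized Cauchy transform. For both see
\cite[Chapters II--IV]{Sa}. Third, the normalized Cauchy transform of $h$ has the
nontangential limit $h$ at $\sigma_0^{\sing}$-almost every point \cite{Po}.

Hence taking boundary values is a contraction from $\cD(\phi_0)$ to
$L^2(\sigma_0^{\sing})$. Both sides of \eqref{Qsing} are continuous on $Y_0$ and agree on
a dense set, so they are equal.

Analytic polynomials are dense in $L^2$ of a singular measure. So multiplication by $z$ on
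the Hausdorff completion of $(\dom Q_a,Q_a)$ is unitarily equivalent to multiplication by
$t$ on $L^2(\sigma_0^{\sing})$. Since $Q_a$ does not change when $a$ is shifted, all the
measures $\sigma_n^{\sing}$ are equivalent. This gives the last assertion.
\end{proof}

Let $\check X_s$ be the closure of $H^2$ in $X_s$. Let $Q_{\max}$ be $0$ on $\check X_s$
and $\infty$ elsewhere.

\begin{corollary}\label{extreme}
The forms $0$ and $Q_{\max}$ are the smallest and the largest norming forms for $s$. Both
give absolutely continuous matrices. The function $s$ determines $a$ if and only if
$\check X_s=X_s$. The function $\phi_0$ is Arov-regular if and only if $Q_a=Q_{\max}$.
\end{corollary}

\begin{proof}
The shift and the backward shift are continuous on $X_s$ and preserve $H^2$. So $Q_{\max}$
is a norming form. Every norming form vanishes on $\check X_s$ by lower semicontinuity.
The first three assertions now follow from Theorems \ref{main} and \ref{struct}. By
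\cite[Corollary 5.13]{GKPY}, regularity means that $\cL H^2$ is dense in $\ell^2$, that
is, $\dom Q_a=\check X_s$.
\end{proof}

\begin{example}
Suppose that $|T|\ge|p|$ on $\bbT$, where $p\not\equiv0$ is a polynomial with all zeros on
$\bbT$. Then $pX_s\subset H^2$. By the proof of Theorem \ref{struct} for $Q=0$, the
polynomial multiples of one function are dense in $X_s$. Hence
$X_s/\check X_s\cong\bbC[z]/(p_0)$ for a divisor $p_0$ of $p$.

In this quotient the domain of a norming form is an ideal, generated by a divisor $r$ of
$p_0$. The form $g\mapsto Q(rg)$ is a nonnegative Toeplitz form that vanishes on the
multiples of $p_0/r$. So
\[
Q(rg)=\sum_jc_j|g(\zeta_j)|^2,\qquad c_j\ge0,
\]
where $\zeta_j$ are the distinct zeros of $p_0/r$. Every choice of $r$ and $c_j$ gives a
norming form. Thus the missing data are finitely many integers and norming constants, as
in the rational case of \cite{TT}.
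\end{example}

In general the missing data are much richer.

\begin{proposition}\label{anytype}
Let $E\subset\bbT$ be closed. Let $s\in\bS$ satisfy $s\ge0$ and
$1-s^2\le C\operatorname{dist}(t,E)^2$. Then for every finite positive measure $\nu$ on
$E$ there is $a\in\Sz$ with the reflection coefficient $s$ and with $\sigma_0^{\sing}$
equivalent to $\nu$.
\end{proposition}

Such an $s$ exists whenever $\log\operatorname{dist}(t,E)\in L^1$, for instance for the
ternary Cantor set.

\begin{proof}
Note that $m(E)=0$ and $0\le1-s\le|T|$. For $F\in H^2$ we have $F=v+P_+(1-s)F$, so
$\|F\|\le\sqrt2\,\|F\|_s$. Hence $H^2$ is closed in $X_s$.

For $g\in L^2(\nu)$ put $F_g(z)=\int(1-\ovl\zeta z)^{-1}g(\zeta)\,\nu(d\zeta)$. This
function is analytic off $E$, so its boundary function lies in $N^+\cap N^-$. Both $TF_g$
and $sF_g-F_g$ are bounded by $C'\|g\|_{L^2(\nu)}$. So $g\mapsto F_g$ is a bounded map
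into $X_s$. If $F_g\in H^2$, then $F_g\in H^2\cap N^-=\{0\}$, and $g=0$ by the F. and
M. Riesz theorem.

Define $Q(h+F_g)=\int|g|^2d\nu$ for $h\in H^2$, and $Q=\infty$ on all other functions. By
the above, $Q$ is well defined and closed. It is shift invariant, since
$zF_g-F_{\zeta g}$ is a constant. Theorem \ref{main} gives $a$ with the data $(s,Q)$. By
the proof of Theorem \ref{struct}, the multiplication operators on $L^2(\nu)$ and
$L^2(\sigma_0^{\sing})$ are unitarily equivalent. So the measures are equivalent.
\end{proof}

\section{Ablowitz--Ladik equation}

The right-hand side of the equation is locally Lipschitz on $\ell^2$. Moreover,
$\|\dot a\|\le2\|a\|$ and $|\partial_\tau\rho_n^2|\le4\rho_n^2$. So the equation defines a
global continuous flow on $\Sz$. For finitely supported initial data, the classical theory
\cite{AL,APT} gives, in our normalization,
\[
s_\tau=\omega s,\qquad \omega(z)=e^{-i\tau(z+1/z)}.
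\]

\begin{proof}[Proof of Theorem \ref{AL}]
Let $a^N$ be truncations of $a(0)$. The sequences $a^N(\tau)$ are tame, have the reflection
coefficients $\omega s^N$, and converge to $a(\tau)$. By Lemma \ref{cont},
$s_\tau=\omega s$.

Let $Q(F)<\infty$, and let $F^N$ be optimal for $F$ with respect to $a^N$. Then
\[
J_{\omega s^N}F^N=(u^N,\ P_+\omega v^N)-(0,\ P_+\omega G^N).
\]
By Lemma \ref{weak}, $G^N$ converges uniformly on $|\zeta|=2$. Hence
\[
(P_+\omega G^N)(z)=\frac1{2\pi i}\oint_{|\zeta|=2}
\frac{\omega(\zeta)G^N(\zeta)}{\zeta-z}\,d\zeta
\]
converges in the norm of $H^2$. So $F^N$ is admissible for $F$ with respect to
$a^N(\tau)$. Subtracting the weak limit, we get
\[
J_{\omega s^N}F^N-J_{\omega s}F=\bigl(u^N-u,\ P_+\omega(v^N-v)\bigr)+o(1)
\]
in norm. Proposition \ref{defect} gives $Q_{a(\tau)}(F)\le Q(F)$. Reversing time gives the
opposite inequality. The two forms, including their domains, are therefore equal.
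\end{proof}

\section{Nonlinear Schr\"odinger equation}\label{secNLS}

Let $q\in L^2(\bbR)$ and $k\in\bbC_+$. The Dirac system
\[
A'=-\ovl qB,\qquad B'=-ikB-qA
\]
has a solution with $e^{ikx/2}(A,B)\in L^2(\bbR_+)$, unique up to a factor. Let $f_+(k)$
be its ratio $B/A$ at $x=0$. Let $f_-$ be the same function for the potential
$\ovl{q(-x)}$. We use the following result of Sylvester--Winebrenner \cite{SW} and Denisov
\cite{De}, in the form given in \cite[Section 1]{BG2}.

\begin{theorem}\label{SWD}
The map $q|\bbR_+\mapsto f_+$ is a bijection of $L^2(\bbR_+)$ onto the set of Schur
functions $f$ in $\bbC_+$ with $\log(1-|f|^2)\in L^1(\bbR)$. If $q^N\to q$ in $L^2$, then
$f_+^N\to f_+$ in measure and $\log(1-|f_+^N|^2)\to\log(1-|f_+|^2)$ in $L^1(\bbR)$.
\end{theorem}

Identify $\bbC_+$ with $\bbD$ by $z=(k-i)/(k+i)$. Call $(A,B,\cE)$ a \emph{triple} if $A$
is outer, $B/A$ and $\cE$ are Schur functions, $|A|^2-|B|^2=1$ on the boundary, and
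$\log(1-|\cE|^2)\in L^1(m)$. Its reflection coefficient is
\[
s=-\frac{\cE\ovl A+\ovl B}{A+\cE B}.
\]
The triples $(A_0,B_0,\cE_0)$ of sequences $a\in\Sz$ are exactly those with $B=0$ and
$A>0$ at $k=i$.

The triple of a potential $q$ is defined by $B/A=f_+$, $\cE=f_-$, and $A(iy)\to1$ as
$y\to\infty$. For Schwartz potentials its $s$ is the classical reflection coefficient, and
$\|s\|_\infty<1$. Since $\log|1+f_-f_+|^2\le|f_-|^2+|f_+|^2$, we have
\[
0\le-\log(1-|s|^2)\le-2\sum_\pm\log(1-|f_\pm|^2).
\]
By Theorem \ref{SWD} and generalized dominated convergence,
\begin{equation}\label{L1}
q\mapsto\log(1-|s|^2)\ \text{ is continuous from }L^2(\bbR)\text{ to }L^1(\bbR).
\end{equation}

\begin{lemma}\label{cayley}
There is a continuous bijection $q\mapsto a(q)$ of $L^2(\bbR)$ onto the set of all
$a\in\Sz$ with $\log(1-|s|^2)\in L^1(\bbR,dk)$. It preserves $s$.
\end{lemma}

\begin{proof}
The group $SU(1,1)$ acts on triples by
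\[
(A,B,\cE)\mapsto\Bigl(\alpha A+\ovl\beta B,\ \beta A+\ovl\alpha B,\
\frac{\alpha\cE-\ovl\beta}{\ovl\alpha-\beta\cE}\Bigr),\qquad|\alpha|^2-|\beta|^2=1 .
\]
Substitution shows that $s$ is preserved. The action on each set $|A|^2-|B|^2=c>0$ in
$\bbC^2$ is simply transitive. So each orbit contains exactly one triple with $B=0$ and
$A>0$ at a prescribed point of $\bbC_+$. Taking the point $i$ defines $a(q)$.

We must show that an orbit with $\log(1-|s|^2)\in L^1(\bbR)$ contains the triple of exactly
one potential. For such a triple $f_+\in H^2(\bbC_+)$, so $(A,B)(iy)\to(1,0)$. This gives
uniqueness.

For existence, fix a triple in the orbit. Let $\gamma_y\in SU(1,1)$ normalize it at the
point $iy$, and let $f_+^y$, $f^y_-$ be the resulting functions $B/A$ and $\cE$. The outer
function $1+f_-^yf_+^y$ equals $1$ at $iy$. Therefore
\[
\sum_\pm\int_\bbR\log\frac1{1-|f^y_\pm|^2}\,\frac{y^2\,dk}{k^2+y^2}
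=\int_\bbR\log\frac1{1-|s|^2}\,\frac{y^2\,dk}{k^2+y^2}\le\|\log(1-|s|^2)\|_{L^1}.
\]
If $\|\gamma_y\|\to\infty$ along a sequence $y\to\infty$, then $|f_+^y|\to1$ almost
everywhere, contrary to Fatou's lemma. So $\gamma_y$ converges along some sequence
$y\to\infty$. By Fatou's lemma, the limit triple has $\log(1-|f_\pm|^2)\in L^1(\bbR)$.
A further transformation with $\beta=0$ makes $A(iy)\to1$. By Theorem \ref{SWD}, this is
the triple of a potential.

If $q^N\to q$, the triples converge locally uniformly in $\bbC_+$. So do their
normalizations at $i$. Hence $a_n(q^N)\to a_n(q)$ for each $n$. By \eqref{L1},
$T^N(0)\to T(0)$ in the disk variable, and Lemma \ref{cont} gives continuity.
\end{proof}

The map $F\mapsto F(z(k))/(\sqrt\pi\,(k+i))$ is unitary from $L^2(\bbT)$ to $L^2(\bbR)$.
It takes $H^2$ and $H^2_-$ onto $H^2(\bbC_+)$ and $H^2(\bbC_-)$, and it respects
multiplication operators. We use it to transfer $X_s$, $J_s$ and the norming forms to the
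line, and we put $Q_q=Q_{a(q)}$. Theorem \ref{main} and Lemma \ref{cayley} now give the
bijection in Theorem \ref{NLS}.

The multiplier $e^{i\tau k^2}$ is singular at infinity, so the evolution requires a cutoff.
Let $Y$ be the Hilbert space of functions
\[
F(k)=\int_0^\infty f(x)e^{ikx}\,dx,\qquad \operatorname{Im}k>1,\qquad
e^{-x}f\in L^2(\bbR_+),
\]
that is, $F(\cdot+i)\in H^2(\bbC_+)$. Let $Y_-$ be its mirror image, consisting of all $G$
with $G(\cdot-i)\in H^2(\bbC_-)$. We have
\[
-\log|T(k)|\le\frac{\|\log(1-|s|^2)\|_{L^1}}{2\pi\operatorname{Im}k}.
\]
Together with \eqref{TG}, this shows that $X_s\subset Y$ and
\begin{equation}\label{Ybound}
\|F\|_Y+\|G\|_{Y_-}\le C\|F\|_s ,
\end{equation}
where $C$ depends only on a bound for $\|\log(1-|s|^2)\|_{L^1}$.

For $\operatorname{Re}c>0$ let $g_c=e^{-ck^2}$ and $h_c(x)=(4\pi c)^{-1/2}e^{-x^2/4c}$.
For $F\in Y$, extend $f$ by zero and put
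\[
\Pi_cF=\int_0^\infty(h_c*f)(x)e^{ikx}dx,\qquad
K_cF=\int_{-\infty}^0(h_c*f)(x)e^{ikx}dx .
\]
On $H^2(\bbC_+)$ these are the operators $P_+g_c$ and $P_-g_c$. We need three elementary
properties.
\begin{itemize}
\item[(a)] $\Pi_c$ is bounded on $Y$, and for $\varepsilon>0$
\[
\Pi_{2\varepsilon}F-\Pi_\varepsilon\Pi_\varepsilon F
=P_+g_\varepsilon K_\varepsilon F\in H^2(\bbC_+).
\]
\item[(b)] $K_c:Y\to L^2(\bbR)$ is compact, because the kernel $h_c(x-y)e^y$ is square
integrable on $\{x<0<y\}$.
\item[(c)] $K_\varepsilon F\to0$ in $L^2$ as $\varepsilon\downarrow0$, because
$h_\varepsilon*f\to f$ in $L^2(\bbR,e^{-2x}dx)$.
\end{itemize}
By symmetry, $P_+g_c|H^2(\bbC_-)$ extends to an operator $K'_c:Y_-\to L^2(\bbR)$ with the
properties (b) and (c).

For a norming form $Q$ we define
\begin{equation}\label{Qbar}
\ovl Q(F)=\sup_{\varepsilon>0}Q(\Pi_\varepsilon F),\qquad F\in Y .
\end{equation}

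By Tsutsumi's theorem \cite{Ts}, equation \eqref{nls} defines a global continuous flow on
$L^2(\bbR)$; its orbits are the solutions meant in Theorem \ref{NLS}. The flow preserves
the Schwartz class. On that class $s_\tau=\omega s$, where now $\omega=e^{i\tau k^2}$
\cite{FT}.

\begin{lemma}\label{key}
For all $q\in L^2(\bbR)$, $\tau\in\bbR$ and $\varepsilon>0$, we have $s_\tau=\omega s$ and
\begin{equation}\label{keyineq}
Q_{q(\tau)}(\Pi_\varepsilon F)\le Q_q(F),\qquad F\in Y .
\end{equation}
Moreover, $\Pi_\varepsilon F\to F$ in $X_s$ as $\varepsilon\downarrow0$, for every
$F\in X_s$.
\end{lemma}

\begin{proof}
Take Schwartz potentials $q^N\to q$. By Lemma \ref{cayley}, $a(q^N)$ and $a(q^N(\tau))$
are tame approximations of $a(q)$ and $a(q(\tau))$. So $s_\tau=\omega s$ by Lemma
\ref{cont}.

Let $Q_q(F)<\infty$, and let $F^N$ be optimal for $F$. By \eqref{Ybound} and Lemma
\ref{weak}, $F^N\to F$ weakly in $Y$ and $G^N\to G$ weakly in $Y_-$. Put
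\[
\Phi^N=\Pi_\varepsilon F^N=g_\varepsilon F^N-K_\varepsilon F^N\in H^2(\bbC_+).
\]
Since $s^NF^N=v^N-G^N$ and $\omega g_\varepsilon=g_{\varepsilon-i\tau}$,
\begin{equation}\label{JPhi}
\begin{split}
J_{\omega s^N}\Phi^N={}&\bigl(g_\varepsilon u^N,\ P_+\omega g_\varepsilon v^N\bigr)\\
&-\bigl(T^NK_\varepsilon F^N,\ K'_{\varepsilon-i\tau}G^N
+P_+\omega s^NK_\varepsilon F^N\bigr).
\end{split}
\end{equation}
The first vector on the right converges weakly. The second converges in norm, by (b) and
Lemma \ref{cont}.

In particular, $T^N\Phi^N$ converges weakly, so $\Phi^N$ converges locally uniformly in
$\bbC_+$. By (a), the limit equals $\Pi_\varepsilon F$ for $\operatorname{Im}k>1$. Thus
$\Phi^N$ is admissible for $\Pi_\varepsilon F$ with respect to $a(q^N(\tau))$. Subtract the
weak limit in \eqref{JPhi} and use $|g_\varepsilon|\le1$ on $\bbR$. Proposition
\ref{defect} gives
\[
Q_{q(\tau)}(\Pi_\varepsilon F)\le\lim\bigl(\|u^N-u\|^2+\|v^N-v\|^2\bigr)=Q_q(F).
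\]

Finally, apply this argument with $\tau=0$ to the potential with the data $(s,0)$. For
every $F\in X_s$ we get $\Pi_\varepsilon F\in X_s$ and
\[
J_s\Pi_\varepsilon F=(g_\varepsilon u,\ P_+g_\varepsilon v)
-(TK_\varepsilon F,\ K'_\varepsilon G+P_+sK_\varepsilon F).
\]
By (c), the right-hand side tends to $(u,v)$ as $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{NLS}]
By \eqref{keyineq} with $\tau=0$, we have $\ovl Q_q\le Q_q$. On $X_s$ the opposite
inequality follows from the last part of Lemma \ref{key} and lower semicontinuity. So
$\ovl Q_q=Q_q$ on $X_s$, for every potential $q$.

By (a) and \eqref{keyineq}, for every $F\in Y$,
\[
Q_{q(\tau)}(\Pi_{2\varepsilon}F)=Q_{q(\tau)}(\Pi_\varepsilon\Pi_\varepsilon F)
\le Q_q(\Pi_\varepsilon F).
\]
Hence $\ovl Q_{q(\tau)}\le\ovl Q_q$ on $Y$. Reversing time gives equality. Restricting to
$X_{s_\tau}$ completes the proof.
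\end{proof}

\begin{corollary}
For both equations, the flow maps the set of data with the reflection coefficient $s$
bijectively onto the set of data with the reflection coefficient $s_\tau$, and preserves
the order of norming forms. Consequently, uniqueness of the inverse scattering problem and
Arov regularity persist in time.

The classical Marchenko procedure uses only $s_\tau$ and minimizes in \eqref{recon} over
the closure of $H^2$. It always produces a solution of the equation. This solution has the
prescribed initial value if and only if that value has $Q=Q_{\max}$.
\end{corollary}

\begin{proof}
The flow is invertible, and $Q_1\le Q_2$ implies $\ovl Q_1\le\ovl Q_2$. So, by Theorems
\ref{AL} and \ref{NLS}, the flow induces an order isomorphism of the sets of norming forms.
It takes the largest form to the largest form. It remains to apply Corollary
\ref{extreme}.
\end{proof}

\begin{thebibliography}{99}

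\bibitem{AL} M. J. Ablowitz and J. F. Ladik, \emph{Nonlinear differential-difference
equations and Fourier analysis}, J. Math. Phys. \textbf{17} (1976), 1011--1018.

\bibitem{APT} M. J. Ablowitz, B. Prinari and A. D. Trubatch, \emph{Discrete and Continuous
Nonlinear Schr\"odinger Systems}, Cambridge Univ. Press, 2004.

\bibitem{Ar} D. Z. Arov, \emph{$\gamma$-generating matrices, $J$-inner matrix-functions and
related extrapolation problems}, J. Soviet Math. \textbf{52} (1990).

\bibitem{BD} R. Bessonov and S. Denisov, \emph{Sobolev norms of $L^2$-solutions to the
nonlinear Schr\"odinger equation}, Pacific J. Math. \textbf{331} (2024).

\bibitem{BG1} R. Bessonov and P. Gubkin, \emph{Stability of Schur's iterates and fast
solution of the discrete integrable NLS}, arXiv:2402.02434.

\bibitem{BG2} R. Bessonov and P. Gubkin, \emph{Direct and inverse spectral continuity for
Dirac operators}, arXiv:2505.00485.

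\bibitem{DM} G. Dal Maso and U. Mosco, \emph{Wiener's criterion and $\Gamma$-convergence},
Appl. Math. Optim. \textbf{15} (1987), 15--63.

\bibitem{De} S. Denisov, \emph{Continuous analogs of polynomials orthogonal on the unit
circle. Krein systems}, arXiv:0908.4049.

\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of
Solitons}, Springer, 1987.

\bibitem{GKPY} L. Golinskii, A. Kheifets, F. Peherstorfer and P. Yuditskii,
\emph{Scattering theory for CMV matrices: uniqueness, Helson--Szeg\H{o} and Strong
Szeg\H{o} theorems}, arXiv:1008.3284.

\bibitem{KPY} A. Kheifets, F. Peherstorfer and P. Yuditskii, \emph{On scattering for CMV
matrices}, preprint, 2007.

\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu and S. Zhang, \emph{Global flows for the cubic
nonlinear Schr\"odinger equation without decay assumptions}, arXiv:2609.23324.

\bibitem{PVY} F. Peherstorfer, A. Volberg and P. Yuditskii, \emph{CMV matrices with
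asymptotically constant coefficients. Szeg\H{o} over Blaschke class, scattering theory},
arXiv:0710.5213.

\bibitem{Po} A. Poltoratski, \emph{Boundary behavior of pseudocontinuable functions},
St. Petersburg Math. J. \textbf{5} (1994), 389--406.

\bibitem{Ry} A. Rybkin, \emph{Norming constants of embedded bound states and bounded
positon solutions of the Korteweg--de Vries equation}, arXiv:2112.08574.

\bibitem{Sa} D. Sarason, \emph{Sub-Hardy Hilbert Spaces in the Unit Disk}, Wiley, 1994.

\bibitem{Si} B. Simon, \emph{Orthogonal Polynomials on the Unit Circle}, Parts 1 and 2,
Amer. Math. Soc., 2005.

\bibitem{SW} J. Sylvester and D. Winebrenner, \emph{Linear and nonlinear inverse
scattering}, SIAM J. Appl. Math. \textbf{59} (1998), 669--699.

\bibitem{TT} T. Tao and C. Thiele, \emph{Nonlinear Fourier analysis}, arXiv:1201.5129.

\bibitem{Ts} Y. Tsutsumi, \emph{$L^2$-solutions for nonlinear Schr\"odinger equations and
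nonlinear groups}, Funkcial. Ekvac. \textbf{30} (1987), 115--125.

\bibitem{VY} A. Volberg and P. Yuditskii, \emph{On the inverse scattering problem for
Jacobi matrices with the spectrum on an interval, a finite system of intervals or a Cantor
set of positive length}, Comm. Math. Phys. \textbf{226} (2002), 567--605.

\bibitem{KdV} \emph{An inverse scattering transform for KdV with general square-integrable
initial data}, preprint, arXiv:2612.42381.

\end{thebibliography}
\end{document}
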